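# Twisted commutative algebras of degree three are noetherian, and the Lie varieties $\mathfrak N_c\mathfrak N_3$ are Specht

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Throughout, $k$ is a field of characteristic zero.

Domokos and Drensky [DD] study invariants of Lie nilpotent algebras through the enveloping algebra of the free nilpotent Lie algebra $L_p(V)$. The Poincaré–Birkhoff–Witt (PBW) filtration transfers their problem, equivariantly, to the commutative algebra $\operatorname{Sym}(L_p(V))$. Weyl's polarization theorem then gives uniformity in $\dim V$.

We apply this idea to the finite basis problem for Lie algebras. The commutative statement that it requires was itself open. We prove it through a version of Weyl polarization for syzygies.

**The Specht problem.** A variety is *Specht* if it and all its subvarieties are defined by finitely many identities. It is open whether every variety of Lie algebras over $k$ is finitely based [Dre, Problem 8.9].

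Let $\mathfrak N_c\mathfrak N_d$ be the variety of Lie algebras $L$ with $\gamma_{c+1}(\gamma_{d+1}L)=0$, where $\gamma_i$ denotes the lower central series. Among these, the varieties previously known to be Specht are $\mathfrak N_c\mathfrak N_1$ (Krasilnikov [Kr]) and $\mathfrak N_1\mathfrak N_2$ (Volichenko); see the 2026 survey [Dre]. Stovba [St] treated all $\mathfrak N_c\mathfrak N_d$, but for identities in a bounded number of variables.

**Theorem A.** *For every $c$, the variety $\mathfrak N_c\mathfrak N_3$ is Specht.*

**The noetherianity problem.** A *twisted commutative algebra* (tca) is a commutative algebra in the category of polynomial functors. It is *noetherian* if submodules of finitely generated modules, in that category, are finitely generated. A long-standing problem asks whether every finitely generated tca over $k$ is noetherian. The main previous results are the following; see also [DL, §1.4].

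- Noetherianity holds for tca's generated in degree one (Snowden [Sn1]).
- It holds for $\operatorname{Sym}(S^2V)$, $\operatorname{Sym}(\Lambda^2V)$ and close variants (Nagpal–Sam–Snowden [NSS]).
- It holds for $\operatorname{Sym}(V\oplus S^2V)$ and $\operatorname{Sym}(V\oplus\Lambda^2V)$ (Sam–Snowden [SS2], who deduce it for $U(L_2(V))$).
- The chain condition on *radical* ideals holds for cubics (Derksen–Eggermont–Snowden [DES]) and in general (Draisma [Dra]).
- Noetherianity fails in positive characteristic (Ganapathy [Ga]).

**Theorem B.** *Every tca over $k$ that is finitely generated in degrees at most $3$ is noetherian.*

This settles the whole of degree two, and to my knowledge gives the first noetherian free tca's with a cubic generator. For example, every $GL_\infty$-stable ideal of polynomial functions on cubic forms, or on tuples of tensors of order three, is generated by finitely many orbits.

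The general Specht problem and noetherianity in degrees at least four are not settled here. The restriction on the degree enters only in Step 3 of Section 5.

Sections 2–5 prove Theorem B, and Section 6 deduces Theorem A. The use of finiteness of Tor follows [NSS]. The use of shifts to eliminate a generator follows [Dra]. Section 4 adapts the Kempf–Lascoux–Weyman technique; compare [SS1].

## 2. Conventions and tameness

We need super coefficients. A *superspace* is a finite-dimensional $\mathbb Z/2$-graded vector space. A *polynomial functor* is a functor $M=\bigoplus_\lambda M_\lambda\otimes S_\lambda$ on superspaces, with arbitrary $\mathbb Z/2$-graded multiplicity spaces $M_\lambda$. It is graded by $|\lambda|$. Elements are taken to be even or odd, and Koszul signs are suppressed.

In Sections 2–5, an *algebra* is a supercommutative algebra in this semisimple category. Ideals and modules are also taken in the category. *Finitely generated* (f.g.) means generated by a subfunctor of finite length.

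We use three standard facts.

**(F1)** (Super Schur–Weyl duality [BR].) We have $S_\lambda(k^{r|s})\ne0$ if and only if $\lambda_{r+1}\le s$. The nonzero $S_\lambda V$ are pairwise distinct absolutely simple $\mathfrak{gl}(V)$-modules. Let $t:U\to V$ be a generic linear map, with even and odd indeterminates as entries. Then the coefficients of $(S_\lambda(t))_\lambda$ span $\bigoplus_\lambda\operatorname{Hom}(S_\lambda U,S_\lambda V)$.

Thus the subfunctor generated by $m\in M(U)$ is spanned at $V$ by the coefficients of $M(t)m$. If $U\subset V$, this span is the $\mathfrak{gl}(V)$-module generated by $m$.

**(F2)** Let $M$ be a $B$-module, $b\in B(U)$ and $m\in M(U')$. If $bm=0$ in $M(U\oplus U')$, then the ideal generated by $b$ kills the submodule generated by $m$. This follows from (F1).

**(F3)** ([DEP].) In $\operatorname{Sym}(V\otimes W)=\bigoplus_\nu S_\nu V\otimes S_\nu W$, the ideal $I_\lambda$ generated by the $\lambda$-summand is the sum of the summands with $\nu\supseteq\lambda$.

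The *shift* of $M$ is $\operatorname{Sh}_UM(V)=M(U\oplus V)$. Shifting preserves finite generation. If $M$ is homogeneous, then $\operatorname{Sh}_UM$ is $M$ plus terms of lower degree.

The *width* $w(M)$ is the least $\rho$ such that no constituent of $M$ vanishes on $k^{\rho|\rho}$, or $\infty$ if there is none. So $w(S_\lambda)$ is the side of the Durfee square of $\lambda$, and
$$w(S_\lambda)\le\sqrt{|\lambda|},\qquad w(M\otimes N)\le w(M)+w(N),\qquad w(\operatorname{Sh}_UM)\le w(M).$$

Call $M$ *bounded* if $w(M)<\infty$. By Cauchy's formula, an algebra f.g. in degrees $\le1$ is bounded. Two bounded subalgebras generate a bounded subalgebra. Weyl's polarization principle takes the following form: subfunctors of a functor of width $\le\rho$ are determined by their values on $k^{\rho|\rho}$.

Let $B$ be a f.g. algebra. Its degree zero part $B_0$ is a noetherian ring. Choose a finite length functor $E$ in positive degrees and a map $E\to B$ whose image generates the ideal $B_{>0}$. For a $B$-module $M$, let $H_j(E;M)$ be the homology of the Koszul complex $\Lambda^\bullet E\otimes M$. It is killed by $B_{>0}$.

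**Definition.** The module $M$ is *tame* if every $H_j(E;M)$ is f.g. over $B_0$ and $w(H_j(E;M))=O(\sqrt{j+1})$. The algebra $B$ is *tame* if all its f.g. modules are tame.

**Lemma 2.1.**

1. Tameness does not depend on $E$. A $B/I$-module is tame over $B/I$ if and only if it is tame over $B$.
2. If two terms of a short exact sequence are tame, so is the third.
3. Tame modules are f.g. If $M$ is f.g. and $M/M'$ is tame, then $M'$ is f.g. In particular, tame algebras are noetherian.
4. Bounded f.g. algebras are tame.

*Proof.* (1) A second choice $E'\to B$ lifts to $B\otimes E$. A change of basis in the Koszul complex gives
$$H_j(E\oplus E';M)=\bigoplus_iH_{j-i}(E;M)\otimes\Lambda^iE',$$
and $w(\Lambda^iE')=O(\sqrt i)$. So $E$ and $E\oplus E'$ give the same notion, as do $E'$ and $E\oplus E'$. The same $E$ serves for $B$ and $B/I$.

Parts (2) and (3) follow from the long exact sequence and the graded Nakayama lemma.

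(4) A f.g. module is bounded. So it is noetherian, by polarization and Hilbert's basis theorem. Apply this to $\Lambda^jE\otimes M$, which has width $O(\sqrt{j+1})$. ∎

Theorem B follows from the next statement, taking $D$ to be generated in degrees $\le1$.

**Theorem 2.2.** *Let $B$ be generated by a bounded f.g. subalgebra $D$ and the images of finite length functors $P_2$ and $P_3$, homogeneous of degrees $2$ and $3$. Then $B$ is tame.*

## 3. Prime algebras

The first lemma is a form of Snowden's Nullstellensatz [Sn2].

**Lemma 3.1.** *Let $F$ be a finite length subfunctor of an algebra $A$. If all elements of all $F(U)$ are nilpotent, then $F$ generates a nilpotent ideal.*

*Proof.* It suffices to treat the image of an even or odd morphism $x:V^{\otimes d}\to A$ whose values $x(u_1,\dots,u_d)$ are all nilpotent. We use induction on $d$, the case $d=0$ being clear.

For a new even or odd vector $u$, the map $x(u,-)$ generates a nilpotent ideal of $\operatorname{Sh}_{ku}A$, by induction. Let $N$ be an exponent that works for both parities. Put $W=V^{\otimes(d-1)}$, with its parity shifted if $x$ is odd. Then the map $\operatorname{Sym}(V\otimes W)\to A$ kills $I_{(N)}$ and $I_{(1^N)}$. By (F3) it kills $\operatorname{Sym}^j(V\otimes W)$ for all $j>(N-1)^2$. ∎

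For the rest of this section, $B$ is a f.g. *prime* algebra: $B\neq0$, and products of nonzero ideals are nonzero. By Lemma 3.1, every nonzero ideal contains a non-nilpotent element $h\in B(U)$, for some $U$. Such an element is even.

A module is *torsion* if each of its f.g. submodules is killed by a nonzero ideal. Torsion modules are closed under subquotients, sums and extensions. For non-nilpotent $h\in B(U)$, define the exact functor
$$LM=L_{U,h}M=(\operatorname{Sh}_UM)[1/h].$$

**Lemma 3.2.** *If $LM=0$, then $M$ is torsion. If $M$ is torsion-free, then $\operatorname{Sh}_UM\to LM$ is injective. In particular, non-nilpotent elements of $B$ are non-zero-divisors.*

*Proof.* The first claim follows from (F2). For the second, let $m\in M(U\oplus V)$ be killed by a power of $h$, and let $V'$ be a copy of $U\oplus V$. By the Leibniz rule, the $h$-power torsion of $M(U\oplus V\oplus V')$ is stable under $\mathfrak{gl}(U\oplus V\oplus V')$. By (F1) it contains the copy of $m$ in $M(V')$. By (F2), $m$ is torsion, so $m=0$. ∎

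The next lemma is a module analogue of the shift theorem of [BDES].

**Lemma 3.3.** *Let $M$ be f.g. Given $(U,h)$, one can enlarge $U$ and replace $h$ by a non-nilpotent multiple so that $LM\cong LB\otimes F$, with $F$ of finite length.*

*Proof.* Consider surjections $LB\otimes(F\oplus G)\to LM$, with $F$ and $G$ of finite length, such that all $G$-coefficients of all relations are nilpotent. We start with $G=0$. We will reach $F=0$ by induction on the lengths of the homogeneous parts of $F$, ordered lexicographically from the top degree.

Let $X$ be a simple summand of $F$ of top degree $e$. If all $X$-coefficients of all relations are nilpotent, move $X$ into $G$.

Otherwise some relation, on a superspace $U'$, has a non-nilpotent $X$-coefficient $h'$. Substitute $u\mapsto u+t(u)$, with $t:U'\to V$ generic, and take the part of degree $e$ in $V$. By (F1), for each $y\in X(V)$ we obtain a relation whose $X(V)$-component is $h'y$. So after shifting by $U'$ and inverting $h'$, we may delete $X$ from the generators. Shifting adds only terms of degree $<e$ to $F$, and the condition on $G$ persists. This completes the induction.

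Now $F=0$. Let $I(V)\subset LB(V)$ be the ideal generated by the coefficients of all relations. It is a nil ideal. Each $\partial\in\mathfrak{gl}(U\oplus V)$ acts compatibly on $LB(V)$ and $LM(V)$. Lift this action to the free module by choosing images of the basis elements. The lift preserves the relations, so the Leibniz rule gives $\partial I(V)\subset I(V)$.

Suppose $I\neq0$. Then some $I(V)$ contains a nonzero $b\in B(U\oplus V)$. The ideal of $B$ generated by $b$ contains a non-nilpotent element on some new superspace $V'$. By (F1) this element lies in $I(V\oplus V')$, and by Lemma 3.2 it stays non-nilpotent there. This is a contradiction, so there are no relations. ∎

## 4. Pushforward from a super Grassmannian

Fix $Q=k^{r|s}$. Let $\kappa$ be the rectangle with $r+1$ rows and $s+1$ columns, so that $S_\beta Q=0$ exactly when $\beta\supseteq\kappa$.

A *bundle* is a strict polynomial functor on the following category. Its objects are the superspaces $V=R\oplus Q$, and its morphisms are the linear maps that preserve the subspaces $R$. Examples of bundles are $R$, $V$ and $Q=V/R$. Bundles are graded by total degree. The width of a bundle means its width as a functor of $R$.

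Restricted to block diagonal maps, a bundle is a direct sum of functors $S_\alpha R\otimes S_\beta Q$ with $\beta\not\supseteq\kappa$. In each total degree, the degree in $R$ gives a finite filtration with such direct sums as factors.

For a polynomial functor $M$, put $\pi^*M=M(R\oplus Q)$. Let $\pi_*$ be the right adjoint of $\pi^*$.

The representable projective and injective bundles attached to an object $R_0\oplus Q_0$ are
$$\operatorname{Sym}(R\otimes R_0^*\oplus V\otimes Q_0^*)\quad\text{and}\quad\operatorname{Sym}(V\otimes R_0^*\oplus Q\otimes Q_0^*).$$
Yoneda's lemma and Cauchy's formula therefore give the following, up to parity shifts.

- Every bundle is a quotient of a sum of bundles $R^{\otimes a}\otimes V^{\otimes b}$.
- For $\beta\not\supseteq\kappa$, the space $\operatorname{Hom}(N,S_\alpha V\otimes S_\beta Q)$ is dual to the multiplicity space of $S_\alpha R\otimes S_\beta Q$ in $N$.

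Hence $S_\alpha V\otimes S_\beta Q$ is injective. Taking $N=\pi^*M$ gives
$$\pi_*(S_\alpha V\otimes S_\beta Q)=S_\alpha\otimes S_\beta\qquad(\beta\not\supseteq\kappa).\tag{1}$$
In particular, if $N$ is injective, then $\pi^*M\otimes N$ is injective and $\pi_*(\pi^*M\otimes N)=M\otimes\pi_*N$. We call this the projection formula.

Let $\Theta$ be restriction to block diagonal maps, followed by its right adjoint. It is exact and lax monoidal, and it sends $S_\alpha R\otimes S_\beta Q$ to $S_\alpha V\otimes S_\beta Q$. The unit $N\to\Theta N$ is injective. In each total degree, its cokernel has smaller top degree in $R$ than $N$ has. So
$$\Theta N\to\Theta(\Theta N/N)\to\cdots$$
is a functorial injective resolution of $N$. It is finite in each total degree and respects module structures.

Let $\mathbf R\pi_*N$ be $\pi_*$ of this resolution, with cohomology $\mathbf R^a\pi_*N$. These functors commute with directed colimits. If $N$ is a $\pi^*B$-module killed by $\pi^*I$, then $\mathbf R\pi_*N$ is a complex of $B/I$-modules.

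**Lemma 4.1.** *There is a constant $C=C(r,s)$ such that every bundle $N$ of finite width satisfies*
$$w(\mathbf R^a\pi_*N)\le w(N)+r+s,\qquad \mathbf R^a\pi_*N=0\ \text{ for }a>C(w(N)+1).$$

*Proof.* The terms of the resolution are sums of bundles $S_\alpha V\otimes S_\beta Q$ with $w(S_\alpha)\le w(N)$ and $w(S_\beta)\le r+s$. So the first claim follows from (1).

For the second we may take $N=S_\alpha R\otimes S_\beta Q$. Put $d=|\alpha|$. Let $X$ and $Y$ be large even spaces, and set $H=\operatorname{Sym}(V\otimes(X\oplus Y))/I_\kappa$. The part of $X$-degree $d$ of the Koszul complex
$$\Lambda^\bullet(V\otimes X)\otimes\operatorname{Sym}(Q\otimes(X\oplus Y))$$
is an injective resolution of $\Lambda^d(R\otimes X)\otimes\operatorname{Sym}(Q\otimes Y)$. By (1), $\pi_*$ takes this complex to $\Lambda^\bullet(V\otimes X)\otimes H$. So $\mathbf R^a\pi_*N$ is the multiplicity space of $S_{\alpha'}X\otimes S_\beta Y$ in
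$$\operatorname{Tor}_i^{\operatorname{Sym}(V\otimes X)}(H,k),\qquad i=d-a.$$

This Tor is a subquotient of $F_i\otimes\operatorname{Sym}(V\otimes Y)$, where $F_i$ is the space of $i$-th syzygies of $H$ over $\operatorname{Sym}(V\otimes(X\oplus Y))$. Thus, if $\mathbf R^a\pi_*N\ne0$, then $F_i$ involves some $S_\delta(X\oplus Y)$ with $S_\delta\subset S_{\alpha'}\otimes S_{\beta_0}$ and $\beta_0\subseteq\beta$. Such a $\delta$ satisfies $|\delta|\ge d$ and $w(S_\delta)\le w(N)+r+s$.

Raicu and Weyman [RW, Theorem 3.1] determined these syzygies. Their formula shows that for $i\ge1$ there are $q,e\ge0$ such that $\delta$ contains the $(r+1+q)\times(s+1+q)$ rectangle and
$$|\delta|=(r+1+q)(s+1+q)+e,\qquad i-1\ge q^2+2q+e.$$
Since $q\le w(S_\delta)$, we obtain
$$a\le|\delta|-i\le(r+1)(s+1)+(r+s)\,w(S_\delta).$$
If $i=0$, then $\delta=\emptyset$ and $a=0$. ∎

Now let $W$ be a finite length functor, and put
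$$A=\operatorname{Sym}(V\otimes W(V))/I_\kappa,\qquad \widetilde A=\operatorname{Sym}(Q\otimes W(V))=\pi^*A/(R\otimes W(V)).$$
For an $A$-module $M$, put $\widetilde M=\widetilde A\otimes_{\pi^*A}\pi^*M$.

Let $\mu$ be $\kappa$ with its corner box removed, and let $\mathfrak j\subset A$ be the image of $I_\mu$. A module over $A$ or $\widetilde A$ is *$\mathfrak j$-torsion* if each finite length subobject is killed by a power of $\mathfrak j$.

**Proposition 4.2.** *For every $A$-module $M$, the cone of $M\to\mathbf R\pi_*\widetilde M$ has $\mathfrak j$-torsion cohomology.*

*Proof.* **(a)** *If $M$ is f.g. and $\widetilde M$ is $\mathfrak j$-torsion, then $M$ is $\mathfrak j$-torsion.*

A field-valued point of $A(V)$ is an even pairing between $V$ and $W(V)$. Suppose that $\mathfrak j$ does not vanish at the point. Then the quotient of $V$ by the left kernel is killed by $S_\kappa$ but not by $S_\mu$. By (F1) this quotient has dimension $r|s$.

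An even automorphism of $V$ moves the left kernel to $R$. At the translated point, $M$ and $\widetilde M$ have the same fibre, which is zero. So the fibre of $M$ at the original point is zero too.

By Nakayama's lemma, every element of $\mathfrak j(V)$ acts nilpotently on $M(V)$, for every $V$. By (F2) these elements are nilpotent in $A/\operatorname{ann}M$. Now apply Lemma 3.1.

**(b)** *For every $\widetilde A$-module $N$, the map $\widetilde{\pi_*N}\to N$ has $\mathfrak j$-torsion cokernel.*

This property passes to sums, quotients and tensor products, and it holds for $\widetilde A\otimes V^{\otimes b}$. So it suffices to treat $N=R\otimes\widetilde A$.

The composite $S_\kappa V\to V\otimes S_\mu V\to V\otimes S_\mu Q$ lands in $R\otimes S_\mu Q$, because $S_\kappa Q=0$. By the branching rule it maps onto $R\otimes S_\mu Q$. Tensoring with $S_\mu W(V)$ gives a map $\pi^*(S_\kappa\otimes S_\mu W)\to N$ whose image generates $\mathfrak jN$.

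**(c)** *If $N\to N'$ is a surjection of $\widetilde A$-modules, then $\pi_*N\to\pi_*N'$ has $\mathfrak j$-torsion cokernel.*

Let $F\subset\pi_*N'$ have finite length. The fibre product $N_1=N\times_{N'}(\widetilde A\otimes\pi^*F)$ maps onto $\widetilde A\otimes\pi^*F$. By (1), $\pi_*(\widetilde A\otimes\pi^*F)=A\otimes F$.

Let $K$ be the cokernel of $\pi_*N_1\to A\otimes F$. Then $\widetilde K$ is $\mathfrak j$-torsion by (b), so $K$ is $\mathfrak j$-torsion by (a). The submodule generated by $F$ in the cokernel of $\pi_*N\to\pi_*N'$ is a quotient of $K$. This proves (c).

By (c) and dimension shifting, $\mathbf R^a\pi_*N$ is $\mathfrak j$-torsion for $a>0$. Also by (c), the functor $M\mapsto\pi_*\widetilde M$ is right exact modulo $\mathfrak j$-torsion. The map $M\to\pi_*\widetilde M$ is an isomorphism for free modules, by (1). A free presentation of $M$ finishes the proof. ∎

## 5. Proof of Theorem 2.2

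We use lexicographic induction on the *type* $(\operatorname{length}P_3,\operatorname{length}P_2)$. Type $(0,0)$ is Lemma 2.1(4). Suppose the theorem fails for some type and holds for all smaller types.

### Step 0. A minimal counterexample

In a counterexample, an ideal with tame quotient is f.g. So the ideals with non-tame quotient are closed under unions of chains. By Zorn's lemma we may assume that **$B$ is not tame, but every proper quotient of $B$ is tame.**

Then $B$ is prime. Indeed, suppose $IJ=0$ with $I,J\ne0$, and let $M$ be f.g. Then $M/IM$ is tame, so $IM$ is f.g. As $J$ kills $IM$, this module is tame too. Hence every f.g. $M$ is tame, a contradiction.

Every f.g. torsion module is tame. If $M$ is f.g. and its torsion-free quotient is tame, then its torsion submodule is f.g., so $M$ is tame. We therefore reach a contradiction once we show that **every f.g. torsion-free module is tame.**

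If $P_3\ne0$, let $n=3$ and let $D'\subset B$ be generated by $D$ and $P_2$. Otherwise let $n=2$ and $D'=D$. Put $P=P_n$. The algebra $D'$ is tame by induction, and $D'\otimes\operatorname{Sym}P\to B$ is surjective.

### Step 1. This surjection is not an isomorphism

Suppose $B=D'\otimes\operatorname{Sym}P$. We show by induction on $e\ge-1$ that all f.g. modules generated in degrees $\le e$ are tame, which is a contradiction. The argument is modelled on the shift argument for FI-modules [CEFN]. By Step 0 we may take a torsion-free module $M=(B\otimes F)/K$, with $F$ in degrees $\le e$.

Let $U$ be a superspace and $q$ an even functional on $P(U)$. Define an algebra map $\sigma:B(U\oplus V)\to B(V)$ as follows. On $D'$ it is induced by the projection to $V$. On $P$ it is $p\mapsto p_V+q(p_U)$, where $p_V$ and $p_U$ are the projections of $p$ to $P(V)$ and $P(U)$. It is the identity on $B(V)$. Put
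$$\Sigma M(V)=B(V)\otimes_\sigma M(U\oplus V).$$

The natural map $M\to\Sigma M$ is injective. To see this, choose $L$ with $LM\cong LB\otimes F'$, by Lemma 3.3. After applying $L$, the map becomes the inclusion $LB\otimes F'\to LB\otimes\operatorname{Sh}_UF'$. So its kernel is torsion, hence zero.

Let $M'\subset\Sigma M$ be generated by the part of $\operatorname{Sh}_UF$ of degree $<e$. Both $M'$ and $\Sigma M/M$ are generated in degrees $<e$, so they are tame. Moreover,
$$\Sigma M/M'=(B\otimes F_e)/K_{U,q},$$
where $K_{U,q}(V)$ is the image of $K(U\oplus V)$. The submodules $K_{U,q}$ form a directed family under direct sums of pairs $(U,q)$. Let $K_\infty$ be their union.

Take $y\in K(U\oplus V)$, with image $\bar y\in K_{U,q}(V)$, and take another pair $(U',q')$. Substitute $v\mapsto v+t(v)$ in $y$, with $t:V\to U'$ generic, and specialize using $q\oplus q'$. The result is $\bar y$ translated by $p\mapsto p+q'(P(t)p)$. Its part of degree $n$ in $t$ is the derivative of $\bar y$ along $q'\circ P(t)$. By (F1), as $(U',q')$ varies, the coefficients of these functionals span $P(V)^*$.

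So $K_\infty(V)$ is stable under all partial derivatives in $P(V)$. By Taylor's formula, $K_\infty=K'\otimes\operatorname{Sym}P$ for a submodule $K'\subset D'\otimes F_e$. Since $D'$ is noetherian, $K'$ is f.g. Hence $K_\infty=K_{U,q}$ for some pair $(U,q)$. For this pair,
$$\Sigma M/M'=\big((D'\otimes F_e)/K'\big)\otimes\operatorname{Sym}P.$$
This module is tame, because it has the same Koszul homology as the $D'$-module $(D'\otimes F_e)/K'$. Therefore $\Sigma M$ is tame, and so is $M$.

### Step 2. A decomposable combination of top generators

For superspaces $V$ and $Z$, let $G_i(V;Z)\subset B(V\oplus Z)$ be the subalgebra generated by $D(V\oplus Z)$ and all elements of degree $\le i$ in $Z$. For fixed $U$, the functor $G_1(U;-)$ is bounded.

Write $P=\bigoplus_\lambda P_\lambda\otimes S_\lambda$. An element $\xi\in B(V)\otimes P_\lambda$ defines a map $c_\xi:S_\lambda Z\to B(V\oplus Z)$. Consider those $\xi$ for which
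$$c_\xi(S_\lambda Z)\subset G_{n-1}(V;Z)\quad\text{for all }Z.\tag{2}$$
They form a submodule of $B\otimes P_\lambda$. We claim that it is nonzero for some $\lambda$.

By Step 1 there is a nonzero $f\in(D'\otimes\operatorname{Sym}P)(U)$ that maps to zero in $B$. Choose $f$ of minimal degree in $P$. That degree is positive, so some partial derivative of $f$ is nonzero in $B$.

Substitute $u\mapsto u+t(u)$ in $f$, with $t:U\to Z$ generic, and take the part of degree $n$ in $Z$. Modulo $G_{n-1}(U;Z)$ it equals $\sum_x(\partial f/\partial x)\,P(t)x$, where $x$ runs over a basis of $P(U)$. Extracting coefficients by (F1) proves the claim.

Fix a basis of $P_\lambda$. Choose a minimal subset $c_0,\dots,c_m$ such that the module $\Xi$ of solutions of (2) supported on this subset is nonzero. By minimality, each coordinate map $\Xi\to B$ is injective.

Choose $\xi=\sum h_ic_i\in\Xi(U)$ with $h_0$ non-nilpotent. For any $\xi'=\sum h_i'c_i\in\Xi(U\oplus V)$, the zeroth coordinate of $h_0\xi'-h_0'\xi$ vanishes. Hence
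$$h_0\xi'=h_0'\xi.\tag{3}$$
Taking $\xi'$ with $h_i'$ non-nilpotent, we see from Lemma 3.2 that each $h_i$ is non-nilpotent. In particular all the $h_i$ are even, and all the $c_i$ have the same parity.

### Step 3. Linear factors of finite rank

**Lemma 5.1.** *After enlarging $U$, there exist a non-nilpotent $g\in B(U)$, finitely many natural maps $\ell_\alpha:V\to B(U\oplus V)$, a finite length functor $W$ and a morphism $\ell:V\otimes W(V)\to B(V)$ with the following properties.*

1. *$g\,c_\xi(S_\lambda Z)$ lies in the sum of $G_1(U;Z)$ and the ideal generated by all $\ell_\alpha(Z)$.*
2. *After substituting a generic $t:U\to V$ in $\ell_\alpha(v)$, all coefficients lie in $\ell(v\otimes W(V))$.*
3. *The induced map $\operatorname{Sym}(V\otimes W(V))\to B$ kills some $I_\kappa$.*

*Proof.* If $n=2$, take $g=1$, no maps $\ell_\alpha$, and $W=0$.

Let $n=3$, and regard each $c_{\xi'}$ as a trilinear map through a fixed surjection $Z^{\otimes3}\to S_\lambda Z$. Let $Z_0$ have an even basis $z,z'$. Define $\mathcal E(V)$ to be the part of
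$$B(V\oplus Z_0)/G_1(V;Z_0)$$
that is bilinear in $z,z'$. It is a f.g. $B$-module.

By Lemma 3.3, we may enlarge $U$ and choose a multiple $h$ of $h_0$ so that $L\mathcal E\cong LB\otimes F$. A basis of the degree zero part $F_0$ is represented by finitely many bilinear maps $q_\beta$ with values in $LB$. Let $\varphi_\beta:L\mathcal E\to LB$ be the corresponding coordinate functions.

Modulo $G_1$, a trilinear element of $G_2$ is a sum of products of a linear and a bilinear element. So (2) gives, modulo $G_1(U;Z)[1/h]$,
$$c_\xi(z_1,z_2,z_3)\equiv\sum_\beta\big(l_{1\beta}(z_1)q_\beta(z_2,z_3)+l_{2\beta}(z_2)q_\beta(z_1,z_3)+l_{3\beta}(z_3)q_\beta(z_1,z_2)\big),\tag{4}$$
where the $l_{p\beta}$ are natural linear maps with values in $LB$.

For $\xi'\in\Xi(V)$ and $v\in V$, let $\theta_p(\xi',v)\in\mathcal E(V)$ be the class of $c_{\xi'}$ with $v$ in slot $p$ and $z,z'$ in the other two slots. It is $B$-linear in $\xi'$. Terms of (4) in which $z$ and $z'$ lie in different factors vanish in $\mathcal E$. So in $L\mathcal E(V)$ we have
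$$\theta_p(\xi,v)=\sum_\beta l_{p\beta}(v)\,q_\beta\qquad(v\in V).\tag{5}$$

Choose $N$ so that each $\psi_\beta=h^N\varphi_\beta$ maps $\operatorname{Sh}_U\mathcal E$ into $\operatorname{Sh}_UB\subset LB$. For $\alpha=(p,\beta)$ put
$$\ell_\alpha(v)=h^Nl_{p\beta}(v)=\psi_\beta\theta_p(\xi,v).$$
Clearing denominators in (4) gives property 1, with $g$ a power of $h$.

Let $e$ bound the degrees of the $\ell_\alpha$ in $U$. The space $\operatorname{Sym}^{\le e}(U^*\otimes V)$ is dual to the polynomials of degree $\le e$ in $t:U\to V$. Let $W(V)$ be the sum of one copy of this space for each $\alpha$, with parity shifted if $\ell_\alpha$ is odd. Write $t_*$ for substitution of $t$. For $\omega$ in the copy indexed by $\alpha$, define $\ell(v\otimes\omega)=\omega(t_*\ell_\alpha(v))$. This gives property 2.

To prove property 3, take $\xi'\in\Xi(V)$ and $v\in V$. By (3),
$$h_0'\,\ell_\alpha(v)=h_0\,\psi_\beta\theta_p(\xi',v).$$
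Apply $t_*$, which is $B(V)$-linear, and then apply $\omega$. We obtain
$$h_0'\,\ell(v\otimes\omega)=\chi_\omega\big(\theta_p(\xi',v)\big),\tag{6}$$
where $\chi_\omega:\mathcal E(V)\to B(V)$ is the $B(V)$-linear map $y\mapsto\omega(t_*(h_0\psi_\beta y))$.

Now let $V$ be the direct sum of a new copy of $U$ and an arbitrary $V_1$. Take $\xi'$ to be the copy of $\xi$, and invert the copy of $h$. Then $h_0'$ is a unit. Also $\theta_p(\xi',v)\in LB(V_1)\otimes F_0$ for all $v\in V$. This holds by (5) for $v\in V_1$, and by degree for $v$ in the copy of $U$.

By (6), the pairing $\ell$ therefore factors over $LB(V_1)$ through a free module of total rank $3\dim F_0$. This rank does not depend on $V_1$. So a fixed large rectangle $\kappa$ has $I_\kappa$ mapping to zero in every $LB(V_1)$. By Lemma 3.2 it maps to zero in $B$. ∎

Choose $\kappa$ minimal in property 3. It is nonempty, because $B\ne0$. It is also a rectangle. Otherwise $\kappa=\kappa_1\cup\kappa_2$ for two smaller partitions, and $I_{\kappa_1}I_{\kappa_2}\subset I_{\kappa_1}\cap I_{\kappa_2}=I_\kappa$ would contradict primeness.

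We apply Section 4 with this $\kappa$. The map $\ell$ makes $B$ an $A$-algebra. By minimality $\mathfrak jB\ne0$, so $\mathfrak j$-torsion $B$-modules are torsion. When $n=2$ we have $\kappa=(1)$ and $Q=0$.

### Step 4. A model of smaller type

Let $\mathbb P=\operatorname{Proj}k[T_0,\dots,T_m]$. All sheaves below are quasi-coherent, and all constructions are made on the standard affine charts and their intersections. Put
$$\mathcal B=(B\otimes\mathcal O_{\mathbb P})\Big/\Big(h_i'T_j-h_j'T_i\ :\ \sum h_i'c_i\in\Xi\Big).$$
On the chart $T_i\neq0$, put $c^{(i)}=\sum_j(T_j/T_i)c_j$. It maps $X$ to $\mathcal B$, where $X$ is $S_\lambda$ with the common parity of the $c_j$. On this chart $c_\xi=h_ic^{(i)}$.

Let $\rho=w(G_1(U;-))$. Let $Y_e\subset\operatorname{Sym}^eX$ be the sum of the constituents of width $>\rho$. Define a sheaf of algebras in bundles by
$$\widehat{\mathcal B}=\widetilde{\mathcal B}\big/\big(c^{(i)}(Y_e(R)):e\ge0\big).$$
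These ideals glue, because the $c^{(i)}$ differ by units on overlaps.

**(a)** *On each chart, $\widehat{\mathcal B}$ is a tame algebra in the variable $R$.*

It is a quotient of $(\operatorname{Sh}_QB)[T_0/T_i,\dots,T_m/T_i]$. Replace the generator $c_i$ by $c^{(i)}$. By construction, $c^{(i)}$ generates a bounded subalgebra. Combine this subalgebra with $\operatorname{Sh}_QD$ and the generators of degree $\le1$ into one bounded f.g. subalgebra.

If $n=3$, the length of $P_3$ has dropped, since shifting $P_2$ and $P_3$ creates only generators of degree $\le2$. If $n=2$, then $Q=0$ and the length of $P_2$ has dropped. In both cases the induction hypothesis applies.

**(b)** *In $\widetilde{\mathcal B}$, each $c^{(i)}(Y_e(R))$ is killed by $\pi^*I$ for a nonzero ideal $I\subset B$.*

Work in $\operatorname{Sh}_U\mathcal B$ modulo the ideal generated by the $\ell_\alpha$. By Lemma 5.1(1), $(gh_i)^ec^{(i)}(Y_e)$ lies in the image of $G_1(U;-)$. That image has width $\le\rho$, so $(gh_i)^ec^{(i)}(Y_e)$ vanishes there. Thus $(gh_i)^ec^{(i)}(Y_e(R))$ lies in the ideal generated by the $\ell_\alpha(R)$.

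Substitute a generic map $U\to R\oplus Q$. By Lemma 5.1(2), all coefficients of the $\ell_\alpha(R)$ vanish in $\widetilde{\mathcal B}$. So we may take $I$ to be the ideal generated by $(gh_i)^e$, which is nonzero by Lemma 3.2.

Now let $M$ be a f.g. torsion-free $B$-module. Put
$$\mathcal M=\mathcal B\otimes_BM,\qquad \mathcal N=\widehat{\mathcal B}\otimes_{\pi^*B}\pi^*M,\qquad \mathcal C=\check C(\mathbf R\pi_*\mathcal N),$$
where $\check C$ is the total Čech complex of the standard cover. Then $\mathcal C$ is a complex of $B$-modules in cohomological degrees $\ge0$. It has finitely many terms in each polynomial degree.

**(c)** *The cone of $M\to\mathcal C$ has torsion cohomology.*

Factor the map as
$$M\to\check C(\mathcal M)\to\check C(\mathbf R\pi_*\widetilde{\mathcal M})\to\mathcal C.$$
After applying $L_{U,h_0}$, equation (3) shows that the relations of $\mathcal B$ cut out exactly the section $T_j=(h_j/h_0)T_0$. So the first map becomes a quasi-isomorphism, and Lemma 3.2 applies.

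The second map is covered by Proposition 4.2, applied on each intersection of charts.

For the third map, (b) shows that the kernel of $\widetilde{\mathcal M}\to\mathcal N$ is, on each chart, a directed union of submodules killed by nonzero ideals of $B$. So its derived pushforwards are torsion.

### Step 5. The Koszul homology of $\mathcal C$

Let $E$ generate $B_{>0}$, and put $\mathcal T_j=H_j(\Lambda^\bullet\pi^*E\otimes\mathcal N)$. As a functor of $R$, we have $\pi^*E=E(Q)\oplus E_+$, where $E_+$ has positive degree.

On a chart, $\mathcal T_j$ has a finite filtration by subquotients of $\Lambda^{j-p}E(Q)\otimes H_p(E_+;\mathcal N)$, for $0\le p\le j$. By (a), $\mathcal T_j$ has width $O(\sqrt{j+1})$ and is f.g. over $B(Q)\otimes\mathcal O_{\mathbb P}$. It is killed by $E(Q)$, so it is f.g. over $B_0\otimes\mathcal O_{\mathbb P}$.

Thus $\mathcal T_j$ involves only finitely many $S_\alpha R\otimes S_\beta Q$, and their multiplicity sheaves are coherent over $B_0\otimes\mathcal O_{\mathbb P}$. Apply Lemma 4.1 and Serre's finiteness theorem, the latter over the even part of $B_0$. It follows that
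$$H^b(\mathbb P,\mathbf R^a\pi_*\mathcal T_j)\tag{7}$$
is f.g. over $B_0$ and has width $O(\sqrt{j+1})$. It vanishes unless $a+b\le C'\sqrt{j+1}$, for a constant $C'$.

Put $\mathbb H_i(\mathcal C)=H_i(\Lambda^\bullet E\otimes\mathcal C)$, placing $\mathcal C^a$ in homological degree $-a$. By the projection formula and the hypercohomology spectral sequences, $\mathbb H_i(\mathcal C)$ is filtered by subquotients of the groups (7) with $j-a-b=i$. These spectral sequences converge, because all the complexes are finite in each polynomial degree.

A nonzero contribution requires $j-C'\sqrt{j+1}\le i$. This is impossible for $i\ll0$, and in general it forces $j=O(|i|+1)$. Therefore:

$(*)$ *$\mathbb H_i(\mathcal C)$ vanishes for $i\ll0$, is f.g. over $B_0$, and has width $O(\sqrt{|i|+1})$.*

### Step 6. Descent to $M$

We first show that $H^a(\mathcal C)=0$ for large $a$. Choose $a_0$ with $\mathbb H_{-a}(\mathcal C)=0$ for all $a>a_0$. Suppose some $H^a(\mathcal C)$ with $a>a_0$ is nonzero, and let $d$ be the least polynomial degree in which this occurs.

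Since $E$ has positive degree, the quotient complex $\Lambda^{\ge1}E\otimes\mathcal C$ has, in polynomial degree $d$, no cohomology in cohomological degrees $\ge a_0$. So $H^a(\mathcal C)_d$ injects into $\mathbb H_{-a}(\mathcal C)=0$ for every $a>a_0$. This is a contradiction.

Suppose now that the top cohomology of $\mathcal C$ is in degree $a>0$. Then $H_0(E;H^a(\mathcal C))=\mathbb H_{-a}(\mathcal C)$, so $H^a(\mathcal C)$ is f.g. It is torsion by (c), hence tame. So the truncation $\tau_{<a}\mathcal C$ again satisfies $(*)$. Repeating this finitely many times shows that $H^0(\mathcal C)$ is tame.

Finally, $M$ is torsion-free, so by (c) it embeds in $H^0(\mathcal C)$ with torsion cokernel. This cokernel is f.g., hence tame. Therefore $M$ is tame. This contradicts Step 0 and proves Theorem 2.2, and with it Theorem B. ∎

## 6. Proof of Theorem A

We now work with ordinary polynomial representations of $GL=GL_\infty$. Let $\mathbf V$ have basis $x_1,x_2,\dots$. The first step is the PBW transfer of [DD], applied to modules.

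**Proposition 6.1.** *Let $\mathfrak g$ be a Lie algebra in polynomial representations, of finite length and in degrees $\le3$. Then every f.g. equivariant $U(\mathfrak g)$-module satisfies the ascending chain condition (ACC) on $GL$-stable submodules.*

*Proof.* Filter the module by applying the PBW filtration to a finite length generating subrepresentation. The associated graded module is f.g. over $\operatorname{Sym}\mathfrak g$, which is noetherian by Theorem B. Nested submodules with the same associated graded module are equal. ∎

Let $\mathfrak f$ be the free Lie algebra on $\mathbf V$. Put
$$\mathfrak r=\gamma_4\mathfrak f,\qquad\mathfrak g=\mathfrak f/\mathfrak r=L_3(\mathbf V),\qquad\mathcal U=U(\mathfrak g),\qquad M=\mathfrak r/[\mathfrak r,\mathfrak r].$$
The relation module $M$ lies in the standard exact sequence of left $\mathcal U$-modules
$$0\to M\to\mathcal U\otimes\mathbf V\to\mathcal U\to k\to0.$$
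The first map is $m\mapsto\sum_i\partial_i(m)\otimes x_i$, where the $\partial_i$ are the Fox derivatives. For a right $\mathcal U$-module $Y$, the induced map $\delta:Y\otimes_{\mathcal U}M\to Y\otimes\mathbf V$ therefore satisfies
$$\ker\delta=\operatorname{Tor}_2^{\mathcal U}(Y,k)=H_2(\mathfrak g;Y).\tag{8}$$

For $u\in M$, take the derivation of $\mathfrak f$ that sends $x_i$ to a lift of $u$ and the other generators to zero. It induces on $M$ the $\mathcal U$-linear operator
$$a_{i,u}(m)=\partial_i(m)\,u.$$
These operators span a $GL$-stable nonunital associative algebra $\mathfrak a$.

**Lemma 6.2.** *Let $0\le p\le e$, and let $X$ be a f.g. equivariant right $\mathcal U^{\otimes e}$-module. Then $X_p=X\otimes_{\mathcal U^{\otimes p}}M^{\otimes p}$ satisfies ACC on subspaces stable under $GL$, the $p$ copies of $\mathfrak a$, and the remaining $e-p$ copies of $\mathcal U$.*

*Proof.* We use induction on $p$, for all $X$ at once. The case $p=0$ is Proposition 6.1 for $\mathfrak g^{\oplus e}$.

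For the induction step put $Y=X_p$. Let $\mathcal U$ denote the $(p+1)$-st copy, and let $\Omega$ consist of $GL$ and all the other operators on $Y$. Let $N_1\subset N_2\subset\cdots$ be a chain of stable subspaces of $Y\otimes_{\mathcal U}M$.

The coordinates of $\delta(N_j)$ generate an $\Omega$-stable $\mathcal U$-submodule of $Y$. By induction these submodules stabilize, say at $Y'$. If $y_i$ is the $i$-th coordinate of $\delta(z)$, then $a_{i,u}z=y_i\otimes u$. So for large $j$, the subspace $N_j$ contains the image of $Y'\otimes_{\mathcal U}M$. By (8), the quotient of $N_j$ by this image lies in $H_2(\mathfrak g;Y/Y')$.

It remains to show that this homology satisfies ACC on $\Omega$-stable subspaces. By the Chevalley–Eilenberg complex, it is a subquotient of $Y\otimes\Lambda^2\mathfrak g$ on which the diagonal action of $\mathfrak g$ is trivial.

Filter $\Lambda^2\mathfrak g$ by degree. This gives a finite filtration of $Y\otimes\Lambda^2\mathfrak g$ with factors $(X\otimes F)_p$, where $F$ has finite length and trivial $\mathfrak g$-action. By induction, $Y\otimes\Lambda^2\mathfrak g$ satisfies ACC for $\mathfrak g$ and $\Omega$ together. Hence the homology satisfies ACC for $\Omega$ alone. ∎

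**Lemma 6.3.** *The space $M^{\otimes e}$ satisfies ACC on subspaces stable under $GL$ and all the operators $\sum_{i=1}^e1^{\otimes(i-1)}\otimes a\otimes1^{\otimes(e-i)}$ with $a\in\mathfrak a$.*

*Proof.* Put $\mathcal A=(k\oplus\mathfrak a)^{\otimes e}$. Lemma 6.2, with $X=\mathcal U^{\otimes e}$ and $p=e$, gives ACC for $GL$ and $\mathcal A$. In characteristic zero the displayed operators generate the fixed ring $\mathcal A^{\mathfrak S_e}$. We pass to this ring by a standard averaging argument, in the style of Lorenz and Passman.

Let $\mathcal A$ act on $\bigoplus_{\sigma\in\mathfrak S_e}M^{\otimes e}$, with the action on the $\sigma$-th summand twisted by $\sigma$. This finite direct sum satisfies ACC for $GL$ and $\mathcal A$. Given $N\subset M^{\otimes e}$ stable under $GL$ and $\mathcal A^{\mathfrak S_e}$, put
$$N^\sharp=\operatorname{span}\{(\sigma(b)z)_\sigma:\ b\in\mathcal A,\ z\in N\}.$$
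It is stable under $GL$ and $\mathcal A$. Summing coordinates maps $N^\sharp$ onto $N$. So $N\mapsto N^\sharp$ preserves strict inclusions, which proves the lemma. ∎

*Proof of Theorem A.* Subvarieties of $\mathfrak N_c\mathfrak N_3$ correspond to the fully invariant ideals of $\mathfrak f$ that contain $\gamma_{c+1}\mathfrak r$. Such ideals are stable under $GL$ and, by linearization, under derivations.

Consider an ascending chain of such ideals. It induces chains in $\mathfrak f/\mathfrak r$ and in $\gamma_e\mathfrak r/\gamma_{e+1}\mathfrak r$ for $1\le e\le c$. The first chain stabilizes because $\mathfrak f/\mathfrak r$ has finite length.

The iterated bracket maps $M^{\otimes e}$ onto $\gamma_e\mathfrak r/\gamma_{e+1}\mathfrak r$. It is compatible with $GL$ and with the derivations that define $\mathfrak a$. So the other chains stabilize by Lemma 6.3, and the original chain stabilizes too.

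The variety $\mathfrak N_c\mathfrak N_3$ is defined by one identity. Hence each of its subvarieties is finitely based. ∎

The same argument shows, for any $d$, that noetherianity of tca's f.g. in degrees $\le d$ would imply that every $\mathfrak N_c\mathfrak N_d$ is Specht.
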